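# Free interpolation and harmonic majorants in weighted Bergman spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a space of analytic functions on the disk grows beyond the Hardy spaces, Carleson's interpolation condition changes. It becomes a harmonic majorant condition in big Hardy–Orlicz spaces and a density condition in the standard Bergman spaces. We characterize the free interpolating sequences of the weighted space $A^p_\omega$, $0<p\le\infty$, for every weight $\omega$ of bounded hyperbolic oscillation. No symmetry, convexity or lower curvature bound is assumed. The answer is one geometric inequality over sawtooth regions, which covers both Carleson's and Seip's theorems and has an equivalent form in terms of harmonic majorants.For $p<\infty$ we also show that uniformly bounded peak functions suffice for interpolation. An example shows that densities over rectangles cannot replace the sawtooth regions.

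## 1. Introduction

Let $X$ be a space of holomorphic functions on the unit disk $\mathbb D$, and let $\Lambda\subset\mathbb D$ be a sequence of distinct points. One wants to know when the values on $\Lambda$ of functions in $X$ are constrained by their size alone.

**Definition.** $\Lambda$ is *free interpolating* for $X$, written $\Lambda\in\operatorname{Int}X$, if the trace $X|\Lambda$ is stable under multiplication by bounded sequences.

Put
$$b_a(z)=\frac{a-z}{1-\bar az},\qquad \rho(z,a)=|b_a(z)|,\qquad D(a,r)=\{z:\rho(z,a)<r\}.$$
Let $B_\lambda$ be the Blaschke product of $\Lambda\setminus\{\lambda\}$. In the Hardy spaces the answer is Carleson's condition $\inf|B_\lambda(\lambda)|>0$ [Ca, SS]. This remains so in Hardy–Orlicz spaces lying between two Hardy spaces [Ha1]. In the Nevanlinna and Smirnov classes, harmonic majorants take over [HMNT]. Hartmann proved the following intermediate result.

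**Theorem** ([Ha2]). *Let $\varphi$ be strongly convex and satisfy the $\Delta_2$-condition. Let $\mathcal H_\Phi$ consist of the Smirnov functions $f$ with $\varphi(\log|f|)\in L^1(\mathbb T)$. Then $\Lambda\in\operatorname{Int}\mathcal H_\Phi$ if and only if $\log(1/|B_\lambda(\lambda)|)\le P[w](\lambda)$ on $\Lambda$ for some $0\le w\in L^\varphi(\mathbb T)$.*

The question behind this work, pursued in [Ha3], is what becomes of Carleson's condition as the space grows. The space $\mathcal H_\Phi$ is a union of growth spaces $\{|f|\le Ce^u\}$ with *harmonic* $u=P[w]$. We study the other direction of growth, in which $u$ is not harmonic and $\Lambda$ need not be a Blaschke sequence.

Several cases of this problem are known.

- Seip [Se1] treated the standard weights by means of a density; see also [HKZ].
- Schuster and Seip [ScS] showed that peak functions suffice in the classical Bergman spaces.
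- Densities also settle the case $(1-|z|^2)^2\Delta u\asymp1$; see [BO], [OS] and [Se2].
- For radial weights, the passage from Bergman to Hardy spaces was described by Seip [Se3].

We know of no earlier characterization for nonradial weights whose curvature may degenerate or change sign. Such spaces can look like Hardy spaces in some parts of the disk and like Bergman spaces in others.

Call a measurable function $\omega:\mathbb D\to(0,\infty)$ *regular* if $\omega(z)\le C\omega(w)$ whenever $\rho(z,w)\le1/2$. Let $A^p_\omega$ be the space of holomorphic $f$ for which
$$\|f\|=\Big(\int_{\mathbb D}|f|^p\omega\,dA\Big)^{1/p}\quad(p<\infty),\qquad \|f\|=\sup_{\mathbb D}|f|\,\omega\quad(p=\infty)$$
is finite. We assume only that $A^p_\omega\neq\{0\}$. With $L=\frac1{2\pi}\Delta$, set
$$K(z)=\sup_{\|f\|\le1}|f(z)|,\qquad \ell(z)=\log\big[(1-|z|^2)^{1/p}K(z)\big],\qquad \mu_\omega=L\ell .$$
For $p=2$, the measure $\mu_\omega$ is, up to normalization, the difference between the curvatures of the Bergman kernel of $\omega$ and of the Szegő kernel. We will see that it belongs to the class $\mathcal B$ of real Radon measures $\sigma$ with $\sup_a|\sigma|(D(a,1/2))<\infty$. If $\Lambda$ is separated, then $\nu=\sum_\lambda\delta_\lambda$ is also in $\mathcal B$.

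For a dyadic arc $I$ of normalized length $|I|$, with halves $I'$ and $I''$, put
$$T_I=\{r\zeta:\zeta\in I,\ 1-|I|\le r<1\},\qquad Q_I=T_I\setminus(T_{I'}\cup T_{I''}).$$
Let $z_I\in Q_I$ be the point above the middle of $I$ with $1-|z_I|^2=|I|$. A *sawtooth region with base $I$* is a set
$$S=T_I\setminus\bigcup_{J\in\mathcal P}T_J,$$
where $\mathcal P$ is a finite partition of $I$ into dyadic arcs. Finally, for $\sigma\in\mathcal B$ let
$$V_\sigma(z,w)=\frac12\int|b_a(z)-b_a(w)|^2\,d\sigma(a).$$

Here is our main result.

**Theorem 1.1.** *Let $0<p\le\infty$, let $\omega$ be regular, and suppose that $A^p_\omega\ne\{0\}$. The following are equivalent.*

*(a) $\Lambda\in\operatorname{Int}A^p_\omega$.*

*(b) $\Lambda$ is separated, and there are $\varepsilon\in(0,1)$ and $C$ such that*
$$\sum_{\lambda\in\Lambda\cap S}(1-|\lambda|^2)\le(1-\varepsilon)\int_S(1-|z|^2)\,d\mu_\omega+C|I| \tag{1.1}$$
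*for every dyadic arc $I$ and every sawtooth region $S$ with base $I$.*

*(c) $\Lambda$ is separated, and there is $\varepsilon\in(0,1)$ such that, with $\sigma=\nu-(1-\varepsilon)\mu_\omega$, the functions $V_\sigma(\cdot,w)$, $w\in\mathbb D$, have harmonic majorants $h_w$ with $\sup_wh_w(w)<\infty$.*

*(d) $A^p_\omega|\Lambda=\{(a_\lambda):(a_\lambda/K(\lambda))\in\ell^p\}$, and there is a bounded linear interpolation operator.*

*If $p<\infty$, they are also equivalent to:*

*(e) There are functions $f_\lambda$ with $\sup\|f_\lambda\|<\infty$, $f_\lambda(\lambda)=K(\lambda)$ and $f_\lambda=0$ on $\Lambda\setminus\{\lambda\}$.*

For $p=\infty$ and $\omega=1$ we have $\mu_\omega=0$, and (1.1) is the Carleson measure condition. The Laplacian can often be removed from the statement.

**Corollary 1.2.** *If $K$ is itself regular, then in (b) one may replace (1.1) by*
$$\sum_{\lambda\in\Lambda\cap S}(1-|\lambda|)\le(1-\varepsilon)\sum_{J\in\mathcal P}|J|\big(\ell(z_J)-\ell(z_I)\big)+C|I|.$$

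For the standard weights, $\ell=\alpha\log\frac1{1-|z|^2}+\text{const}$. The sum on the right is then the entropy $\alpha\sum|J|\log(|I|/|J|)$, and we recover Seip's theorem in a form involving Korenblum's density [HKZ, Chapter 5].

The equivalence of (b) and (c) is a general fact about majorants. Write $\sigma^*(S)=\int_S(1-|z|^2)\,d\sigma$.

**Theorem 1.3.** *For $\sigma\in\mathcal B$ the following are equivalent.*

*(a) The functions $V_\sigma(\cdot,w)$ have harmonic majorants $h_w$ with $\sup_wh_w(w)<\infty$.*

*(b) There is $C$ such that, for all dyadic $I$ and all sawtooth regions $S$ with base $I$,*
$$\sigma^*(S)\le C|I|. \tag{S}$$

In Section 2 we replace $\omega$ by a subharmonic weight, using a curvature equation. A link between such equations and Bergman spaces appears in Kraus's work on critical sets [Kr]. Section 3 proves necessity. The main difficulty there is to gain the factor $1-\varepsilon$ without a lower bound on the curvature.

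Section 4 identifies the trace. It combines the function $V_\sigma(\cdot,0)$, which Luecking introduced to study zero sets [Lu], with the exponential damping in Jones's interpolation formula [Jo]. Section 5 proves Theorem 1.3 and Corollary 1.2; for a related dyadic approach to majorants, see [BNT]. Section 6 contains the example.

**Question.** Theorem 1.1 complements Hartmann's theorem and does not contain it. What is the common generalization, for instance to the spaces $\mathcal H_\Phi\cdot A^\infty_\omega$ or to Bergman–Orlicz spaces?

## 2. Weighted Bergman spaces

Constants may depend on $p$, $\omega$ and the bounds in the hypotheses, but not on the points or functions being estimated.

### 2.1. Potentials

Let
$$s(z,a)=1-\rho(z,a)^2=\frac{(1-|z|^2)(1-|a|^2)}{|1-\bar az|^2},\qquad d\tau=\frac{dA}{\pi(1-|z|^2)^2}.$$
Then $L\log|b_a|=\delta_a$, $L|b_a|^2=2s(\cdot,a)^2\tau$ and $\int s(z,\cdot)^2d\tau=1$. Since $s(z,\cdot)$ is regular uniformly in $z$, we have $\int s(z,a)^2d|\sigma|(a)\le C$ for $\sigma\in\mathcal B$. Define
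$$\tilde\sigma=\Big(\int s(\cdot,a)^2d\sigma(a)\Big)\tau,\qquad E_\sigma(z)=\int\Big(\log\rho(z,a)+\tfrac12s(z,a)\Big)d\sigma(a).$$
Then
$$LE_\sigma=\sigma-\tilde\sigma,\qquad LV_\sigma(\cdot,w)=\tilde\sigma. \tag{2.1}$$

The kernel of $E_\sigma$ is nonpositive, and it is $O(s^2)$ for $\rho\ge1/2$. Hence $E_\sigma$ is *bounded in the mean*, that is,
$$\sup_a\int_{D(a,1/2)}|E_\sigma|\,d\tau<\infty.$$
It is bounded if $|\sigma|\le C\tau$.

A computation gives
$$|b_a(z)-b_a(w)|^2=\frac{s(z,a)s(a,w)}{s(z,w)}-s(z,a)s(a,w).$$
So $V_\sigma$ is symmetric and Möbius covariant. It vanishes on the diagonal and is bounded for $\rho(z,w)\le1/2$. Moreover
$$V_\sigma(z,w)=\frac12\int\frac{(1-|a|^2)^2\,|1-\bar wz|^2}{|1-\bar az|^2\,|1-\bar aw|^2}\,d\sigma(a)+O(1). \tag{2.2}$$

**Lemma 2.1.** *Let $0\le\kappa\in\mathcal B$ and $t>0$. Then, uniformly in the free variable,*
$$\int\frac{(1-|w|^2)^2}{|1-\bar wz|^2}\,e^{-tV_\kappa(z,w)}d\kappa(w)\le C,\qquad \int s(z,w)\,e^{-tV_\kappa(z,w)}d\kappa(z)\le C.$$

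*Proof.* Let $\theta$ be a positive measure, $g$ a real measurable function, and $F(x)=\theta\{g\le g(x)\}$. Then $\theta\{F\le y\}\le y$ for all $y\geq 0$, and therefore
$$\int e^{-cF}d\theta\le1/c. \tag{2.3}$$

For the first estimate take $d\theta(a)=(1-|a|^2)^2|1-\bar az|^{-2}d\kappa(a)$ and $g(a)=|1-\bar az|$. If $g(a)\le g(w)$, then
$$|1-\bar aw|\le|1-\bar az|+|z-w|\le2|1-\bar wz|.$$
By (2.2), $V_\kappa(z,w)\ge F(w)/8-C$, and (2.3) applies.

For the second estimate we may assume $w=0$. Let $\Gamma_\zeta=\{z:|\zeta-z|<2(1-|z|)\}$ for $\zeta\in\mathbb T$. If $a,z\in\Gamma_\zeta$ and $|a|\le|z|$, then $|1-\bar az|\le4(1-|a|)$. Hence, for $z\in\Gamma_\zeta$,
$$V_\kappa(z,0)\ge\tfrac1{32}\,\kappa\{a\in\Gamma_\zeta:|a|\le|z|\}-C.$$
By (2.3), $\int_{\Gamma_\zeta}e^{-tV_\kappa(z,0)}d\kappa(z)\le C$. Now integrate in $\zeta$, using that $\{\zeta:z\in\Gamma_\zeta\}$ has length at least $c(1-|z|^2)$. ∎

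The next proposition is proved in Section 5, using only this subsection.

**Proposition 2.2.** *Let $\sigma\in\mathcal B$.*

*(i) If $LU\ge\sigma$ for some $U$ bounded in the mean, then (S) holds. The constant depends only on the bounds for $U$ and $\sigma$.*

*(ii) Suppose that $\sigma^*(Q_I)=M_I-M_{I'}-M_{I''}$ for all $I$, where $|M_I|\le C|I|$. Then $\tilde\sigma=LU$ for a bounded smooth function $U$.*

*(iii) If (S) holds, there are $0\le\gamma\in\mathcal B$ and a bounded smooth function $U$ with $LU=\tilde\sigma+\tilde\gamma$.*

We will also use the following consequence of mollification. If $v$ is the sum of a subharmonic and a continuous function, and $Lv\ge\theta$ where $\theta$ has locally bounded density, then
$$Le^v\ge e^v\theta. \tag{2.4}$$

### 2.2. A subharmonic weight

Averaging $\log\omega$ over hyperbolic disks changes it by a bounded function. So we assume from now on that $\omega$ is smooth and $|L\log\omega|\le C\tau$. Put $q=\omega/(1-|z|^2)$ and $G(a,z)=\log(1/\rho(a,z))$.

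**Lemma 2.3.** *Let $p<\infty$. To each bounded smooth function $n\ge0$ one can associate a subharmonic function $\psi_n$, possibly $\equiv-\infty$, with the following properties.*

*(i) $\psi_n\le\psi_0$ and $e^{p\psi_n}q\le C(1-|z|^2)^{-2}$.*

*(ii) If $\psi_n\not\equiv-\infty$, then it is continuous and solves*
$$Lu=n\tau+e^{pu}q\,dA. \tag{2.5}$$

*(iii) If $v$ is subharmonic, $Lv\ge n\tau$ and $\int e^{pv}\omega\,dA<\infty$, then for all $a\in\mathbb D$*
$$e^{pv(a)}\le p\,e^{p\psi_n(a)}\int G(a,\cdot)\,e^{pv}q\,dA, \tag{2.6}$$
$$\int G(a,\cdot)\,e^{pv}q\,dA\le\frac C{1-|a|^2}\int e^{pv}\omega\,dA. \tag{2.7}$$

*Proof.* For $r<1$ and $t\in\mathbb R$, let $u_{r,t}$ solve (2.5) in $\{|z|<r\}$ with boundary value $t$. It exists by the method of sub- and supersolutions: $t$ is a supersolution, and $t-C_{r,t}(r^2-|z|^2)$ is a subsolution. The right side of (2.5) increases with $u$, so the comparison principle holds.

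Suppose that $\{|z-a|<R\}\subset\{|z|<r\}$, with $R\le(1-|a|)/4$. On this disk $q\ge c\,q(a)$. Hence, for a large constant $C$,
$$\frac1p\log\frac{CR^2}{q(a)\,(R^2-|z-a|^2)^2}$$
is a supersolution there, and it is infinite on the boundary. This gives $e^{pu_{r,t}(a)}q(a)\le CR^{-2}$.

Consequently $u_{r,t}$ increases to a solution $u_r$ as $t\to\infty$. By comparison, $u_r$ decreases as $r\to1$. We call the limit $\psi_n$. Property (i) follows from the last bound and from comparison with the case $n=0$. If $\psi_n\not\equiv-\infty$, the convergence takes place in $L^1_{\rm loc}$, and (2.5) passes to the limit. The Laplacian of $\psi_n$ is then locally bounded, which gives (ii).

For (iii), let $W=e^{p(v-u_{r,t})}$. By (2.4), $LW\ge-p\,e^{pv}q\,dA$. The maximum principle in $\{|z|<r\}$ gives
$$W(a)\le e^{-pt}\max_{|z|\le r}e^{pv}+p\int G(a,\cdot)\,e^{pv}q\,dA.$$
Letting $t\to\infty$ and then $r\to1$ yields (2.6).

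To prove (2.7), split the integral. Outside $D(a,1/4)$ we have $G(a,z)\le C(1-|z|^2)/(1-|a|^2)$. On $D(a,1/4)$ the sub-mean value property gives
$$e^{pv}\le\frac{C}{(1-|a|^2)^2\,\omega(a)}\int e^{pv}\omega\,dA,$$
while $\int_{D(a,1/4)}G(a,\cdot)\,q\,dA\le C(1-|a|^2)\,\omega(a)$. ∎

**Proposition 2.4.** *There is a continuous subharmonic function $\psi$, with $\mu:=L\psi\le C\tau$, such that $\ell-\psi$ is bounded and*
$$\|f\|^p=\int|f|^pe^{-p\psi}(1-|z|^2)\,d\mu\quad(p<\infty),\qquad \|f\|=\sup|f|e^{-\psi}\quad(p=\infty).$$

*Proof.* For $p<\infty$ take $\psi=\psi_0$. Lemma 2.3(iii), applied to $v=\log|f|$, shows that $\psi\not\equiv-\infty$ and $\ell\le\psi+C$. The norm formula is equation (2.5).

For $p=\infty$ let $\psi$ be the largest subharmonic minorant of $w=-\log\omega$. The norm formula and the inequality $\ell\le\psi$ are immediate. To bound $L\psi$, choose $h=-C\log(1-|z|^2)$ with $Lh\ge Lw$.

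On a disk $D\Subset\mathbb D$, let $u$ be the sum of $h$ and the Poisson integral of $(\psi-h)|\partial D$. Then $u$ and $u-w$ are subharmonic, so $u\le w$. Replacing $\psi$ by $\max(u,\psi)$ in $D$ therefore gives another subharmonic minorant of $w$. Hence $u\le\psi$. Thus $\psi-h$ has the super-mean value property, and $L\psi\le Lh$.

It remains to bound $\ell$ from below. By (2.1), the function $\psi-E_\mu-V_\mu(\cdot,a)$ is harmonic. So there is a zero-free holomorphic function $F_a$ with
$$|F_a|\asymp e^{\psi-V_\mu(\cdot,a)}\ \text{ on }\mathbb D,\qquad |F_a|\asymp e^\psi\ \text{ on }D(a,1/2). \tag{2.8}$$
Put $f=F_a\,(1-|a|^2)^{1/p}(1-\bar az)^{-2/p}$. Then $\|f\|\le C$. This is clear for $p=\infty$, and it is the second estimate of Lemma 2.1 for $p<\infty$. Evaluating at $a$ gives $\ell(a)\ge\psi(a)-C$. ∎

Since $\log K$ is subharmonic, $\mu_\omega\ge-\frac2p\tau$. Testing $\mu_\omega-\mu=L(\ell-\psi)$ against bump functions then shows that $\mu_\omega\in\mathcal B$. By Proposition 2.2(i), both $\pm(\mu_\omega-\mu)$ satisfy (S). **We may therefore replace $\mu_\omega$ by $\mu$ in (1.1).**

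## 3. Necessary condition

We prove that (a) implies (e) for all $p$, that (e) implies (b) for $p<\infty$, and that (a) implies (b) for $p=\infty$.

### 3.1. Peak functions

Assume (a), and give the trace its quotient (quasi-)norm. By the closed graph theorem, multiplication by $\ell^\infty$ on the trace is separately continuous. It is then jointly continuous, by uniform boundedness. So there is $M$ such that, whenever $|a_\lambda|\le|f(\lambda)|$ on $\Lambda$, the sequence $(a_\lambda)$ has an interpolant of norm at most $M\|f\|$. Taking sequences supported at one point gives (e).

Now assume (e). By Proposition 2.4 and (2.8), the modulus of $f_\lambda/F_\lambda$ on $D(\lambda,1/2)$ is at most a constant times its value at $\lambda$. By Schwarz's lemma, there is $\delta\in(0,1/8)$ such that
$$|f_\lambda|\ge c\,(1-|z|^2)^{-1/p}e^\psi\quad\text{on }D(\lambda,3\delta). \tag{3.1}$$
In particular $\Lambda$ is separated, and the disks $D_\lambda=D(\lambda,\delta)$ are disjoint.

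Fix a smooth radial function $\eta\ge0$, compactly supported in $D(0,\delta)$, with $\int\eta\,d\tau=1$. Put
$$n=\sum_\lambda\eta\circ b_\lambda,\qquad e_\Lambda(z)=\sum_\lambda\Big(\log\rho(z,\lambda)-\int\log\rho(z,w)\,\eta(b_\lambda(w))\,d\tau(w)\Big).$$
The term with index $\lambda$ vanishes outside $D_\lambda$, by the mean value property. Hence
$$Le_\Lambda=\nu-n\tau,\qquad e_\Lambda=\log|b_\lambda|+O(1)\ \text{ on }D_\lambda, \tag{3.2}$$
and $e_\Lambda$ is bounded in the mean.

### 3.2. The case $p<\infty$

Let $v_\lambda=\log|b_\lambda f_\lambda|-e_\Lambda$. Since $b_\lambda f_\lambda$ vanishes on $\Lambda$, this function is subharmonic and $Lv_\lambda\ge n\tau$.

Outside the disks $D_{\lambda'}$ we have $e^{v_\lambda}\le|f_\lambda|$. On $D_{\lambda'}$ we have $e^{v_\lambda}\asymp|b_\lambda f_\lambda/b_{\lambda'}|$. The maximum principle on $D(\lambda',1/4)$ and the sub-mean value property give
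$$\int_{D_{\lambda'}}e^{pv_\lambda}\omega\,dA\le C\int_{D(\lambda',1/2)}|f_\lambda|^p\omega\,dA.$$
The larger disks have bounded overlap, so $\int e^{pv_\lambda}\omega\,dA\le C$.

Apply Lemma 2.3(iii) to $v_\lambda$ at the points of $D_\lambda$, and use (3.1). We find that $\psi_n\not\equiv-\infty$, and that $U=\psi_n-\psi$ satisfies
$$U\le0\ \text{ on }\mathbb D,\qquad U\ge-C_0\ \text{ on }\bigcup D_\lambda.$$
Subtracting the two equations (2.5) gives
$$LU=n\tau-(1-e^{pU})\,\mu.$$

This identity supplies the gain. Let $\varepsilon=e^{-p(C_0+2)}$. On the open set $\{U>-C_0-2\}$ we have $L\big(U+(1-\varepsilon)\psi\big)\ge n\tau$. Put $U_1=\max(U,-C_0-1)$. Then $U_1+(1-\varepsilon)\psi$ is subharmonic on all of $\mathbb D$, and $U_1=U$ near the support of $n$. So its Riesz measure is at least $n\tau$. By (3.2),
$$L(U_1+e_\Lambda)\ge\nu-(1-\varepsilon)\mu.$$
As $U_1$ is bounded, Proposition 2.2(i) gives (1.1).

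### 3.3. The case $p=\infty$

Here we use the full strength of (a). We first construct $g\in A^\infty_\omega$ with $|g|\asymp e^\psi$ on $\Lambda$.

Since $\Lambda$ is separated, we can choose $\zeta_I\in Q_I$ with $\rho(\zeta_I,\Lambda)\ge c$. Put $y_I=1-|\zeta_I|^2$. Starting from $M_{\mathbb T}=0$, define
$$k_I=\Big\lfloor\frac{M_I+\mu^*(Q_I)}{y_I}\Big\rfloor,\qquad M_{I'}=M_{I''}=\frac{M_I+\mu^*(Q_I)-k_Iy_I}{2}.$$
Then $0\le M_I\le C|I|$, and the integers $k_I\ge0$ are bounded.

Let $\gamma=\sum k_I\delta_{\zeta_I}$. Proposition 2.2(ii) applies to $\gamma-\mu$ and gives a bounded $U$ with $LU=\tilde\gamma-\tilde\mu$. By (2.1), the function $\psi-E_\mu+U+E_\gamma$ has Riesz measure $\gamma$. It therefore equals $\log|g|$ for a holomorphic $g$. Since $E_\gamma$ is nonpositive and is bounded on $\Lambda$, this $g$ has the required properties.

By §3.1, every sequence with $|a_\lambda|\le e^{\psi(\lambda)}$ now has an interpolant of norm at most a fixed $M$. The same holds on each subset of $\Lambda$. A sawtooth region contains only finitely many points of $\Lambda$. So it suffices to prove (1.1) for finite $\Lambda$, with constants independent of the number of points.

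For each choice of signs $\xi=(\xi_\lambda)$, take $g_\xi$ with $g_\xi(\lambda)=\xi_\lambda e^{\psi(\lambda)}$ and $|g_\xi|\le Me^\psi$. As in the averaging argument of Drury [Dr], let $f_\lambda$ be the mean of $\xi_\lambda g_\xi$ over all $\xi$. Then $f_\lambda(\lambda)=e^{\psi(\lambda)}$, and $f_\lambda$ vanishes at the other points of $\Lambda$. Bessel's inequality gives
$$\sum_\lambda|f_\lambda|^2\le M^2e^{2\psi}. \tag{3.3}$$
Choose $\delta$, $n$ and $e_\Lambda$ for these peak functions as in §3.1. Consider the subharmonic function
$$u=\frac12\log\sum_\lambda|b_\lambda f_\lambda|^2\,e^{|b_\lambda|^2}.$$
By (3.3), $u\le\psi+C$.

The vector-valued function $(b_{\lambda'}f_{\lambda'}/F_\lambda)_{\lambda'}$ is bounded on $D(\lambda,1/2)$ and vanishes at $\lambda$. Schwarz's lemma and (3.1) give two facts on $D_\lambda$:

- $u=\psi+\log|b_\lambda|+O(1)$;
- the term with index $\lambda$ makes up at least a fixed fraction of the sum defining $u$.

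For smooth functions $v_j$ one has
$$L\log\sum_je^{v_j}\ge\sum_j\frac{e^{v_j}}{\sum_ke^{v_k}}\,Lv_j.$$
Since $L|b_\lambda|^2=2s(\cdot,\lambda)^2\tau$, it follows that $Lu\ge c\tau$ on $D_\lambda\setminus\{\lambda\}$. There is also a unit mass at $\lambda$. Thus $Lu\ge\nu+c_1n\tau$ for some $c_1>0$.

By (3.2), the function $u_1=u-e_\Lambda$ satisfies
$$Lu_1\ge(1+c_1)\,n\tau,\qquad u_1\le\psi+C_0,\qquad u_1\ge\psi-C_0\ \text{ on }\bigcup D_\lambda.$$
The subharmonic function $u_2=\max(u_1,\psi-C_0-1)$ still satisfies $Lu_2\ge(1+c_1)n\tau$, and $u_2-\psi$ is bounded. Finally,
$$L\big(u_2-\psi+(1+c_1)e_\Lambda\big)\ge(1+c_1)\nu-\mu.$$
Proposition 2.2(i) gives (1.1), with $1-\varepsilon=1/(1+c_1)$.

## 4. The trace spaces

Clearly (d) implies (a). We now prove that (b) implies (d).

By (b), the measure $\sigma=(1+\frac\varepsilon2)\nu-(1-\frac\varepsilon2)\mu$ satisfies (S). Take $\gamma$ and $U$ from Proposition 2.2(iii), and put
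$$\kappa=\tfrac\varepsilon2(\nu+\mu)+\gamma,\qquad U_1=U-E_\mu.$$
Then $U_1$ is bounded and continuous, and by (2.1)
$$L(\psi+U_1)=\tilde\nu+\tilde\kappa. \tag{4.1}$$
Recall that $K(\lambda)\asymp(1-|\lambda|^2)^{-1/p}e^{\psi(\lambda)}$.

### 4.1. The interpolation operator

By (4.1) and (2.1), the function
$$\psi+U_1+E_\nu-\log|b_\lambda|-V_\kappa(\cdot,\lambda)$$
has Riesz measure $\nu-\delta_\lambda$. So it is the logarithm of the modulus of a holomorphic function.

We have $E_\nu-\log|b_\lambda|\le1/2$ everywhere. By separation, this difference is bounded below at $\lambda$. After normalizing, we obtain functions $G_\lambda$ that vanish on $\Lambda\setminus\{\lambda\}$ and satisfy
$$G_\lambda(\lambda)=e^{\psi(\lambda)},\qquad|G_\lambda|\le Ce^{\psi-V_\kappa(\cdot,\lambda)}.$$

Let $t=\min(p,1)$ and $x_\lambda=a_\lambda e^{-\psi(\lambda)}$. Define
$$Ta(z)=\sum_\lambda x_\lambda\,G_\lambda(z)\Big(\frac{1-|\lambda|^2}{1-\bar\lambda z}\Big)^{2/t},\qquad H(z,\lambda)=\frac{(1-|\lambda|^2)^2}{|1-\bar\lambda z|^2}\,e^{-tV_\kappa(z,\lambda)}.$$
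Then $Ta(\lambda)=a_\lambda$ and
$$|Ta|\,e^{-\psi}\le C\sum_\lambda|x_\lambda|\,H(\cdot,\lambda)^{1/t}.$$
Since $\nu+\mu\le2\kappa/\varepsilon$, Lemma 2.1 gives
$$\sum_\lambda H(z,\lambda)\le C,\qquad\int H(z,\lambda)(1-|z|^2)\,d\mu(z)\le C(1-|\lambda|^2).$$

For $p=\infty$, the first inequality shows that the series converges locally boundedly and that $\|Ta\|\le C\sup|x_\lambda|$.

For $p<\infty$ we have
$$|Ta|^pe^{-p\psi}\le C\sum_\lambda|x_\lambda|^pH(\cdot,\lambda).$$
This follows from subadditivity when $p\le1$, and from Hölder's inequality and the first inequality when $p>1$. Integration and Proposition 2.4 give
$$\|Ta\|^p\le C\sum(1-|\lambda|^2)|x_\lambda|^p\le C\sum|a_\lambda/K(\lambda)|^p.$$
In particular the series converges in norm.

### 4.2. The restriction operator

For $p=\infty$ the trace is contained in the space in (d) by the definition of $K$. Let $p<\infty$, $f\in A^p_\omega$ and $W=|f|^pe^{-p\psi+U_1}$. By (4.1) and (2.4),
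$$LW\ge W\big(\tilde\nu-(p+1)\mu\big).$$
Let $m$ be normalized Lebesgue measure on $\mathbb T$. Green's formula gives
$$\int_{|z|<r}\log\frac r{|z|}\,W\,d\tilde\nu\le(p+1)\int G(0,\cdot)\,W\,d\mu+\int_{\mathbb T}W(r\zeta)\,dm(\zeta).$$

Both terms on the right are at most $C\int G(0,\cdot)|f|^pq\,dA$. For the first, use $\mu=e^{p\psi}q\,dA$. For the second, use (2.6) together with $\int_{\mathbb T}G(r\zeta,z)\,dm(\zeta)\le G(0,z)$. By (2.7), letting $r\to1$ gives
$$\int(1-|z|^2)\,|f|^pe^{-p\psi}\,d\tilde\nu\le C\|f\|^p.$$

Now $\tilde\nu\ge c\sum_\lambda\mathbf 1_{D(\lambda,1/2)}\,\tau$. The sub-mean value property of $|f/F_\lambda|^p$ and (2.8) give
$$|f(\lambda)|^pe^{-p\psi(\lambda)}\le C\int_{D(\lambda,1/2)}|f|^pe^{-p\psi}d\tau.$$
Hence $\sum|f(\lambda)/K(\lambda)|^p\le C\|f\|^p$, which proves (d).

Condition (c) is equivalent to (b) by Theorem 1.3. So Theorem 1.1 is proved, given the results of the next section. ∎

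## 5. Harmonic majorants

**Proof of Proposition 2.2.** (i) Let $S$ be the sawtooth region defined by $I$ and $\mathcal P$. Let $\mathcal F$ be the family of dyadic arcs $J$ such that $Q_J$ comes within pseudohyperbolic distance $1/2$ of $\partial S$.

The set $\partial S$ lies in the union of the boundaries of the boxes $T_{J_0}$, $J_0\in\mathcal P\cup\{I\}$. Each of these contributes boundedly many arcs per generation to $\mathcal F$, all of length at most $C|J_0|$. Therefore
$$\sum_{J\in\mathcal F}|J|\le C|I|.$$

Let $\chi$ be the invariant convolution of $\mathbf 1_S$ with a smooth radial probability density supported in $D(0,1/2)$. Put $g=(1-|z|^2)\chi$. This is a nonnegative test function. Outside the boxes $Q_J$, $J\in\mathcal F$, we have $\chi=\mathbf 1_S$ and $\Delta g=-4\cdot\mathbf 1_S$. On such a box, $|\Delta g|\le C/|J|$. Hence
$$\sigma^*(S)\le\int g\,d\sigma+C|I|\le\frac1{2\pi}\int U\Delta g\,dA+C|I|.$$
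Since $U$ is bounded in the mean, the last integral is at most
$$C\sum_{Q_J\subset S}|J|^2+C\sum_{J\in\mathcal F}|J|\le C|I|.$$

(ii) Let $\sigma_k$ be the restriction of $\sigma$ to the union of the $Q_I$ with $|I|\ge2^{-k}$. Put
$$U_k(z)=-\frac12\int s(z,a)\,d\sigma_k(a),$$
so that $LU_k=\tilde\sigma_k$. We claim that the $U_k$ are uniformly bounded.

Write $s(z,a)=(1-|a|^2)P_z(a)$, where $P_z(a)=(1-|z|^2)/|1-\bar az|^2$. For $a\in Q_I\cup Q_{I'}\cup Q_{I''}$,
$$|P_z(a)-P_z(z_I)|\le C|I|\,\frac{1-|z|^2}{|1-\bar z_Iz|^3}.$$
Moreover
$$\sum_I|I|^2\frac{1-|z|^2}{|1-\bar z_Iz|^3}\le C\int_{\mathbb D}\frac{1-|z|^2}{|1-\bar az|^3}\,dA(a)\le C. \tag{5.1}$$
Using these estimates twice, we obtain
$$\begin{aligned}-2U_k(z)&=\sum_{|I|\ge2^{-k}}(M_I-M_{I'}-M_{I''})P_z(z_I)+O(1)\\&=\sum_{|I|\ge2^{-k}}\big(M_IP_z(z_I)-M_{I'}P_z(z_{I'})-M_{I''}P_z(z_{I''})\big)+O(1)\\&=M_{\mathbb T}P_z(0)-\sum_{|J|=2^{-k-1}}M_JP_z(z_J)+O(1).\end{aligned}$$
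The last sum is bounded by a constant times the mean of $P_z$ over a circle centered at $0$, and this mean is at most $1$. The claim follows.

A weak-star cluster point $U$ of $(U_k)$ satisfies $LU=\tilde\sigma$. It is smooth by Weyl's lemma.

(iii) Let $M_I$ be the supremum of $\sigma^*(S)$ over the sawtooth regions with base $I$, including the empty one. Then $0\le M_I\le C|I|$ and
$$M_I=\max\big(0,\ \sigma^*(Q_I)+M_{I'}+M_{I''}\big).$$
So the numbers $\gamma_I=M_I-M_{I'}-M_{I''}-\sigma^*(Q_I)$ satisfy $0\le\gamma_I\le C|I|$. Put $\gamma=\sum_I(\gamma_I/|I|)\,\delta_{z_I}$ and apply (ii) to $\sigma+\gamma$. ∎

**Proof of Theorem 1.3.** Assume (b), and take $U$ and $\gamma$ from Proposition 2.2(iii). By (2.1), the function
$$h_w=V_\sigma(\cdot,w)+V_\gamma(\cdot,w)-U+\|U\|_\infty$$
is harmonic. It majorizes $V_\sigma(\cdot,w)$, and $h_w(w)\le2\|U\|_\infty$.

Conversely, assume (a), and let $U=\sup_w\big(V_\sigma(\cdot,w)-h_w\big)$. Then $-\sup_wh_w(w)\le U\le0$. The difference $U-V_\sigma(\cdot,0)$ is the supremum of a family of harmonic functions that is locally bounded above. Hence $LU\ge\tilde\sigma$, and so $L(U+E_\sigma)\ge\sigma$. Proposition 2.2(i) gives (b). ∎

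**Proof of Corollary 1.2.** If $K$ is regular, then $\psi$ has bounded hyperbolic oscillation. Together with $0\le L\psi\le C\tau$, this gives $|\nabla\psi|\le C/(1-|z|)$.

Fix a nonempty sawtooth region $S$ with base $I$, and subtract a constant so that $\psi(z_I)=0$. On $T_I$ we then have
$$|\psi(z)|\le C\Big(1+\log\frac{|I|}{1-|z|}\Big).$$
Apply Green's formula on $S$ to $\psi$ and $g=1-|z|^2$. The terms $\int_S\psi\,\Delta g$ and $\int_{\partial S}g\,\partial_n\psi$ are $O(|I|)$, because $\partial S$ has length $O(|I|)$.

It remains to evaluate $-\frac1{2\pi}\int_{\partial S}\psi\,\partial_ng$. The radial sides contribute nothing, and the top of $T_I$ contributes $O(|I|)$. The top of $T_J$, $J\in\mathcal P$, contributes $2(1-|J|)^2|J|\,(\psi(z_J)+O(1))$. Since $|J|\,|\psi(z_J)|\le C|I|$, we obtain
$$\mu^*(S)=2\sum_{J\in\mathcal P}|J|\big(\ell(z_J)-\ell(z_I)\big)+O(|I|).$$
Finally, separation gives $\nu^*(S)=2\sum_{\lambda\in\Lambda\cap S}(1-|\lambda|)+O(|I|)$. ∎

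## 6. An example

Call a sawtooth region a *rectangle* if all arcs of $\mathcal P$ have the same length. Rectangles play the role of the disks in Seip's density. For general weights they are not enough.

**Proposition 6.1.** *There are a regular weight $\omega$ and a separated sequence $\Lambda$ such that, for $p=\infty$, inequality (1.1) holds with $\varepsilon=1/2$ for all rectangles, but $\Lambda\notin\operatorname{Int}A^\infty_\omega$.*

*Proof.* We label some dyadic arcs with $+$ or $-$. Patterns $\Pi_j$, each occupying $d_j$ generations, are defined by induction. The pattern $\Pi_0$ is empty and $d_0=0$. To place $\Pi_{j+1}$ on an arc $I$:

- label $I$ with $+$;
- place $\Pi_j$ on $I'$;
- place $\Pi_j$ on every arc lying $d_j$ generations below $I''$;
- label with $-$ every arc lying $2d_j+1$ generations below $I$.

Thus $d_{j+1}=2d_j+2$. Place the patterns $\Pi_j$ on pairwise disjoint dyadic arcs $I_j$, and put
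$$\Lambda=\{z_I:I\text{ has label }+\},\qquad\kappa=2\sum_{I\text{ has label }-}\delta_{z_I},\qquad\omega=e^{-V_\kappa(\cdot,0)}.$$

The sequence $\Lambda$ is separated. By (5.1), $|\nabla V_\kappa(\cdot,0)|\le C/(1-|z|)$, so $\omega$ is regular. In Proposition 2.4 we have $\psi=V_\kappa(\cdot,0)$ and $\mu=\tilde\kappa$. Since $\kappa-\tilde\kappa=LE_\kappa$, Proposition 2.2(i) allows us to replace $\mu_\omega$ by $\kappa$ in (1.1).

Consider a copy of $\Pi_j$ on an arc $I$. Let $A_j(k)|I|$ be the contribution of its first $k$ generations to $(2\nu-\kappa)^*$. By induction, $A_j(k)=0$ unless $0<k<d_j$, and
$$A_{j+1}(k)=2+\tfrac12A_j(k-1)+\tfrac12A_j(k-1-d_j),\qquad0<k<d_{j+1}.$$
At most one of the last two terms is nonzero. Hence $A_j(k)\le4$ for all $j$ and $k$.

Let $R$ be a rectangle with base $J$. The maximal subarcs of $J$ with label $+$ are disjoint. Each is the top of a pattern, and these patterns contain all the $+$ labels in $J$. All other labels contribute negatively. Therefore $(2\nu-\kappa)^*(R)\le4|J|$, which is (1.1) with $\varepsilon=1/2$.

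On the other hand, no arc with label $-$ contains an arc with label $+$. Let $S_j$ be the smallest sawtooth region with base $I_j$ that contains $\Lambda\cap T_{I_j}$. Then $\kappa(S_j)=0$, while induction gives $\nu^*(S_j)=j|I_j|$. So (1.1) fails for every $\varepsilon$ and $C$. By Theorem 1.1, $\Lambda$ is not free interpolating. ∎

## References

[BO] B. Berndtsson, J. Ortega-Cerdà, On interpolation and sampling in Hilbert spaces of analytic functions, *J. Reine Angew. Math.* 464 (1995).

[BNT] A. Borichev, A. Nicolau, P. J. Thomas, Harmonic and superharmonic majorants on the disk, *Bull. London Math. Soc.* 38 (2006).

[Ca] L. Carleson, An interpolation problem for bounded analytic functions, *Amer. J. Math.* 80 (1958).

[Dr] S. W. Drury, Sur les ensembles de Sidon, *C. R. Acad. Sci. Paris* 271 (1970).

[Ha1] A. Hartmann, Free interpolation in Hardy–Orlicz spaces, *Studia Math.* 135 (1999).

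[Ha2] A. Hartmann, Interpolation and harmonic majorants in big Hardy–Orlicz spaces, arXiv:math/0603624.

[Ha3] A. Hartmann, Pointwise multipliers in Hardy–Orlicz spaces, and interpolation, arXiv:0710.5066.

[HMNT] A. Hartmann, X. Massaneda, A. Nicolau, P. Thomas, Interpolation in the Nevanlinna and Smirnov classes and harmonic majorants, *J. Funct. Anal.* 217 (2004).

[HKZ] H. Hedenmalm, B. Korenblum, K. Zhu, *Theory of Bergman Spaces*, Springer, 2000.

[Jo] P. W. Jones, $L^\infty$ estimates for the $\bar\partial$ problem in a half-plane, *Acta Math.* 150 (1983).

[Kr] D. Kraus, Critical sets of bounded analytic functions, zero sets of Bergman spaces and nonpositive curvature, *Proc. London Math. Soc.* 106 (2013).

[Lu] D. H. Luecking, Zero sequences for Bergman spaces, *Complex Variables Theory Appl.* 30 (1996).

[OS] J. Ortega-Cerdà, K. Seip, Beurling-type density theorems for weighted $L^p$ spaces of entire functions, *J. Anal. Math.* 75 (1998).

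[ScS] A. P. Schuster, K. Seip, A Carleson-type condition for interpolation in Bergman spaces, *J. Reine Angew. Math.* 497 (1998).

[Se1] K. Seip, Beurling type density theorems in the unit disk, *Invent. Math.* 113 (1993).

[Se2] K. Seip, *Interpolation and Sampling in Spaces of Analytic Functions*, Amer. Math. Soc., 2004.

[Se3] K. Seip, Interpolation and sampling in small Bergman spaces, *Collect. Math.* 64 (2013).

[SS] H. S. Shapiro, A. L. Shields, On some interpolation problems for analytic functions, *Amer. J. Math.* 83 (1961).
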